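# The Ueno–Campana varieties E⁴/μ₆ and E⁵/μ₆ are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be the elliptic curve with an automorphism of order 6, and let $X_n$ be the quotient of $E^n$ by the diagonal action of $\mu_6$. We prove that $X_4$ and $X_5$ are rational over every field of characteristic $\ne 2,3$ containing the cube roots of unity. These were the last two open cases of the rationality problem for Ueno–Campana varieties, and $X_5$ was not known to be unirational. We also prove that both are unirational over every field of characteristic $\neq 2,3$, including $\mathbb Q$. The proof uses the Eisenstein $E_8$ lattice of sections of the surfaces $y^2=x^3+\mathrm{sextic}(t)$ studied by Elkies.

## 1. Introduction

Throughout, $k$ is a field of characteristic $\ne2,3$. For a nonzero element $c$ of an extension of $k$, let $E_c$ be the elliptic curve $y^2=x^3+c$, and put $E=E_1$. The group scheme $\mu_6$ acts on $E$ by $\zeta\cdot(x,y)=(\zeta^2x,\zeta^3y)$. Put
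$$X_n=E^n/\mu_6\qquad\text{(diagonal action).}$$
This variety is birational to
$$y_1^2-x_1^3=y_2^2-x_2^3=\dots=y_n^2-x_n^3$$
in the weighted projective space with $\deg x_i=2$ and $\deg y_i=3$. It parametrizes curves $E_c$ with $n$ marked points.

### Previous results

Over $\mathbb C$, the Ueno–Campana problem [U, Ca] asks when $C^n/\Gamma$ is rational, where $C$ is an elliptic curve and $\Gamma\subset\operatorname{Aut}(C,0)$ acts diagonally. The following was known.

- The quotient is not rational if $n\ge|\Gamma|$ (Ueno [U]). It is classically rational if $n<|\Gamma|$ and $n\le2$.
- For $|\Gamma|=4$ and $n=3$, it is unirational (Catanese–Oguiso–Truong [COT]) and in fact rational (Colliot-Thélène [CT]).
- $X_3$ is rational (Oguiso–Truong [OT]).
- $X_4$ is unirational (Catanese–Oguiso–Verra [COV]).
- $X_5$ is rationally connected (Kollár–Larsen [KL]).

The rationality of $X_4$, and the unirationality and rationality of $X_5$, are posed as open questions in [COV, §1]. See also [O, Question 4.7]. Mellit [Me] showed that positive answers would follow from three curve-counting conjectures, which he supported by computer experiments.

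### New results

**Theorem 1.** *Suppose that $k$ contains a primitive cube root of unity. Then $X_4$ is $k$-birational to $X_3\times\mathbb P^1$, and $X_5$ is $k$-birational to $X_3\times\mathbb P^2$. In particular, $X_4$ and $X_5$ are rational over $k$.*

**Theorem 2.** *Over every field $k$ of characteristic $\ne2,3$, the variety $X_5$ is unirational over $k$. Hence so is $X_n$ for every $n\le5$.*

Together with the results listed above, Theorem 1 completes the solution of the Ueno–Campana problem.

**Corollary 3.** *Let $C$ be a complex elliptic curve, let $\Gamma\subset\operatorname{Aut}(C,0)$ be a subgroup, and let $n\geq1$. Then $C^n/\Gamma$ is rational if and only if $n<|\Gamma|$.*

An automorphism is *primitive* if it preserves no nontrivial rational fibration. Smooth rational varieties with primitive biregular automorphisms of positive entropy were constructed in dimension 3 in [OT] and in all even dimensions $\ge4$ in [O]. Oguiso [O, Corollary 4.6 and its proof] also constructed such an automorphism on the blow-up of $X_5$ at its singular points, which is smooth. Theorem 1 therefore gives the following.

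**Corollary 4.** *There is a smooth complex projective rational fivefold with a primitive biregular automorphism of positive topological entropy.*

### The method and its sources

The starting point is Elkies's paper [E]. For every squarefree sextic $S$, the sections of $y^2=x^3+S(t)$ form the lattice $E_8$, which is free of rank **four** over the Eisenstein integers. Elkies considers the three-dimensional moduli space of sextics with a marking of this lattice. He identifies it with two other moduli spaces by reducing the lattice modulo $2$ and modulo $\sqrt{-3}$.

We evaluate the lattice on a fibre instead. A marked sextic and a value of $t$ give four points on $E_{S(t)}$, hence a point of $X_4$. We show that this map between fourfolds is birational. A fifth point on the fibre is then just a point of the elliptic surface. Because the whole lattice is marked, that surface is a blow-up of the plane over the function field of the moduli space. This gives the rationality of $X_5$.

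Two other ideas should be credited.

- Covering $X_4$ by these rational curves, and seeking a copy of $X_3$ that meets them once, is Mellit's strategy [Me]. He found experimentally that exactly one such curve passes through a general point. For $X_5$ he proposed a different family, attached to the lattice $\Lambda_{10}$, which we do not use.
- In place of curve counting we use the classical Torelli theorem for a del Pezzo surface with an anticanonical elliptic curve; see Mérindol [Mér]. Rains [R, §5] applies it, also with extra automorphisms, to quotients of abelian varieties by reflection groups. We prove the version we need over an arbitrary field.

## 2. The function field of $X_n$

Let $R=\mathbb Z[\omega]$, where $\omega^2+\omega+1=0$. When the ground field contains a primitive cube root of unity $\rho$, we let $R$ act on every $E_c$ by
$$[\omega](x,y)=(\rho x,y).$$
The isomorphisms of elliptic curves $E_c\to E_{c'}$ are the *scalings* $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ with $c'=\lambda^6c$. They are $R$-linear.

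A *configuration of length $n$* over a field $L\supset k$ is a tuple
$$\mathbf P=(E_c;P_1,\dots,P_n),$$
where $c\in L^*$ and each $P_i=(x_i,y_i)\in E_c(L)$ has infinite order. Points with $xy=0$ are torsion, so $x_1y_1\ne0$. There is therefore exactly one scaling that makes the two coordinates of $P_1$ equal, namely $\lambda=x_1/y_1$. Call the result the *normalization* of $\mathbf P$, and put
$$k(\mathbf P)=k\bigl(\lambda^2x_i,\ \lambda^3y_i:\ 1\le i\le n\bigr)\subset L .$$

The normalization is a configuration over $k(\mathbf P)$. Configurations that become isomorphic over an extension of $L$ have the same normalization, and so define the same subfield $k(\mathbf P)$.

**Lemma 2.1.**

(a) *Let $\mathbf G=(E;\mathrm{pr}_1,\dots,\mathrm{pr}_n)$, a configuration over $k(E^n)$. Then $k(\mathbf G)=k(X_n)$.*

(b) *If $\mathbf P$ has length $n$ and $\operatorname{trdeg}_k k(\mathbf P)=n$, then $k(\mathbf P)\cong k(X_n)$ over $k$.*

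(c) *Suppose that $\rho\in k$. Let $\mathbf P,\mathbf P'$ be configurations of length $n$ on the same curve, with $P'_i=\sum_jM_{ij}P_j$ for a matrix $M$ over $R$ of nonzero determinant. Then $k(\mathbf P)$ and $k(\mathbf P')$ have the same transcendence degree over $k$.*

*Proof.* (a) The normalized coordinates are $\mu_6$-invariant, so $k(\mathbf G)\subset k(X_n)$. Moreover $k(E^n)=k(\mathbf G)(\lambda)$, and $\lambda^6=(\lambda^3y_1)^2-(\lambda^2x_1)^3$ lies in $k(\mathbf G)$. Since $E^n\to X_n$ has degree 6, the inclusion is an equality.

(b) Scale $E_c$ to $E$ over $\bar L$. This turns $\mathbf P$ into a point $p\in E^n(\bar L)$. The field $k(p)$ generated by its coordinates contains $k(\mathbf P)$ and is finite over it, as in (a). Hence $\operatorname{trdeg}_kk(\mathbf P)$ is the dimension of the Zariski closure of the image of $p$ in the $k$-variety $E^n$. If this dimension is $n$, then $p$ defines an embedding $k(E^n)\to\bar L$, which carries $k(\mathbf G)$ onto $k(\mathbf P)$.

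(c) The matrix $M$ defines an isogeny of $E^n$, so it preserves the dimension of that closure. ∎

We call the normalization of $\mathbf G$ the *generic configuration* over $k(X_n)$. After adjoining $\rho$ if necessary, its points are $R$-linearly independent, because the projections $E^n\to E$ are.

We will need the rationality of $X_3$ over an arbitrary $k$, so we recall the computation of [OT] and [COV].

**Lemma 2.2.** *$X_3$ is rational over $k$.*

*Proof.* Write the points of the generic configuration as $(z,z)$, $(u_2z,r_2z)$, $(u_3z,r_3z)$. Put $A_i=u_i^3-1\neq0$. Then $r_i^2-1=A_iz$ for $i=2,3$.

Put $d=r_2-1\ne0$ and $s=(r_3-1)/d$, so that $s\neq0,1$. The relation $A_3(r_2^2-1)=A_2(r_3^2-1)$ becomes
$$d\,(A_3-A_2s^2)=2\,(A_2s-A_3).$$
If $A_3=A_2s^2$, then also $A_3=A_2s$, which contradicts $s\ne0,1$. So $d\in k(u_2,u_3,s)$, and then $r_2,r_3,z$ lie in this field too. Thus $k(X_3)=k(u_2,u_3,s)$. ∎

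## 3. Marked del Pezzo surfaces

### The lattice

Let $I$ be the lattice with orthogonal basis $h,e_1,\dots,e_8$, where $h^2=1$ and $e_i^2=-1$. Put
$$\kappa=3h-\sum e_i,\qquad \Lambda=\kappa^\perp .$$
Then $\kappa^2=1$ and $I=\mathbb Z\kappa\oplus\Lambda$, and $\Lambda$ is the negative definite $E_8$ lattice. A *root* is an element $\alpha\in\Lambda$ with $\alpha^2=-2$. Its reflection is $a\mapsto a+(a\cdot\alpha)\alpha$.

Consider the roots
$$\begin{aligned}
\alpha_1&=e_1-e_2, &\qquad \beta_1&=h-e_1-e_3-e_4,\\
\alpha_2&=e_3-e_4, & \beta_2&=h-e_3-e_5-e_6,\\
\alpha_3&=e_5-e_6, & \beta_3&=h-e_5-e_1-e_2,\\
\alpha_4&=e_7-e_8, & \beta_4&=\kappa-e_7 .
\end{aligned}$$
We have $\alpha_j\cdot\beta_j=1$, and roots in different rows are orthogonal. So the rows span four orthogonal root systems of type $A_2$.

Let $\sigma$ be the product of the reflections in the $\alpha_j$, and let $\tau$ be the product of the reflections in the $\beta_j$. Put $w=\sigma\tau$. It fixes $\kappa$ and is a rotation of order 3 in each of the four planes. Hence
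$$w^2+w+1=0\ \text{ on }\Lambda,\qquad \sigma w\sigma=w^{-1}.$$
Letting $\omega$ act as $w$ makes $\Lambda$ a free $R$-module of rank 4. Up to the sign of the form, this is the lattice $E_8^\rho$ of [E]. The involution $\sigma$ is conjugate-linear on $\Lambda$. It fixes $h$ and exchanges $e_{2j-1}$ with $e_{2j}$.

Put
$$v=e_1+e_2-e_3-e_4\in\Lambda,\qquad v^2=-4,\qquad \sigma v=v .$$
For $r\in R$ and $a\in\Lambda$ we have $(ra)^2=r\bar r\,a^2$. So **$Rv$ contains no root**. Also, if $v=ra$, then $r\bar r\le2$. As 2 is not a norm from $R$, the element $r$ is then a unit. Since $R$ is a principal ideal domain, we can fix an $R$-basis
$$b_1,\ b_2,\ b_3,\ b_4=v\quad\text{of }\Lambda.$$

### Standard facts

We use the following facts about del Pezzo surfaces of degree 1 in characteristic $\ne2,3$. See [D] and [K, III.3].

**(D1)** The blow-up of eight distinct points of $\mathbb P^2$ is del Pezzo if and only if no three are collinear, no six lie on a conic, and no cubic through all eight is singular at one of them.

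**(D2)** Over an algebraically closed field, the Picard lattice of such a surface $Y$ is isometric to $I$. Every class $e$ with $e^2=e\cdot K_Y=-1$ is the class of a unique $(-1)$-curve. Contracting eight disjoint $(-1)$-curves gives $\mathbb P^2$.

**(D3)** Over any field, $Y$ has an equation
$$y^2=x^3+A(t_0,t_1)\,x+S(t_0,t_1)\tag{1}$$
in $\mathbb P(1,1,2,3)$, with $\deg A=4$ and $\deg S=6$. The pencil $|-K_Y|$ is given by $(t_0:t_1)$ and has a single base point $o$. All its members are geometrically integral of arithmetic genus 1.

From now on, "member" means member of $|-K_Y|$.

A *marked surface* over $L$ is a del Pezzo surface $Y/L$ of degree 1 together with an isometry $m:I\to\operatorname{Pic}Y$ such that $m(\kappa)=-K_Y$. Since $I$ is unimodular, $\operatorname{Pic}Y=\operatorname{Pic}Y_{\bar L}$. By (D2), the linear system $|m(h)|$ presents $Y$ as the blow-up of $\mathbb P^2_L$ at eight $L$-points $p_i$, with exceptional classes $m(e_i)$. In particular, **a marked surface is rational over $L$**.

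An isomorphism of marked surfaces $(Y,m)\to(Y',m')$ is an isomorphism $\Phi:Y\to Y'$ with $\Phi_*m=m'$.

**Lemma 3.1 (rigidity).** *Let two marked surfaces be defined over $L$, and let $L'/L$ be any field extension. There is at most one isomorphism between them over $L'$. If it exists, it is defined over $L$.*

*Proof.* Such an isomorphism is induced by a projective transformation taking each $p_i$ to $p_i'$. By (D1), the first four points on each side form a projective frame defined over $L$. The transformation is therefore unique and lies in $\mathrm{PGL}_3(L)$. ∎

### Periods

Let $(C,0)$ be an elliptic curve over $L$. Identify $C(L)$ with $\operatorname{Pic}^0C$ by $P\mapsto\mathcal O((P)-(0))$.

A *marked pair on $C$* is a triple $(Y,m,\iota)$, where $(Y,m)$ is a marked surface and $\iota$ is an isomorphism of $C$ onto a member, with $\iota(0)=o$. Its *period* is the homomorphism
$$\psi:\Lambda\to C(L),\qquad \psi(a)=\iota^*m(a).$$
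An isomorphism of marked pairs is an isomorphism $\Phi$ of marked surfaces with $\Phi\iota=\iota'$.

**Lemma 3.2 (Torelli).** *Every homomorphism $\psi:\Lambda\to C(L)$ that is nonzero on all roots is the period of a marked pair over $L$. Two marked pairs on $C$ with the same period are isomorphic.*

*Proof.* Extend $\psi$ to $\tilde\psi:I\to\operatorname{Pic}C$ by $\tilde\psi(\kappa)=\mathcal O((0))$. Then $\deg\tilde\psi(a)=a\cdot\kappa$. So $\tilde\psi(e_i)=\mathcal O((p_i))$ for a unique point $p_i\in C(L)$, and the complete linear system of $\tilde\psi(h)$ embeds $C$ as a plane cubic.

*Existence.* Suppose that two of the $p_i$ coincide, or three are collinear, or six lie on a conic, or a cubic through all eight is singular at $p_i$. In the last three cases, intersect the line, conic or singular cubic with $C$. We find that $\psi$ kills, respectively, a root
$$e_i-e_j,\qquad h-e_i-e_j-e_l,\qquad 2h-e_{i_1}-\dots-e_{i_6},\qquad \kappa-e_i .$$
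This is excluded by hypothesis. By (D1), the blow-up $Y$ of the $p_i$ is del Pezzo.

Give $Y$ its natural marking $m$, and let $\iota$ identify $C$ with its strict transform. Then $\iota^*m=\tilde\psi$. In particular $\iota^*(-K_Y)=\mathcal O((0))$, so $\iota(0)=o$. The period is $\psi$.

*Uniqueness.* Let $(Y,m,\iota)$ have period $\psi$. Since $\iota(0)=o$, we have $\iota^*m=\tilde\psi$. Let $\pi:Y\to\mathbb P^2$ be given by $|m(h)|$.

The curve $\pi\iota(C)$ is a cubic, with multiplicity $\kappa\cdot e_i=1$ at each blown-up point. Thus $\pi\iota$ is the embedding by the complete linear system of $\tilde\psi(h)$. Since $\iota^*m(e_i)=\mathcal O((p_i))$, the blown-up points are the images of the $p_i$. So the pair is isomorphic to the one constructed above. ∎

The vector $v$ singles out one member of the pencil.

**Lemma 3.3.** *A marked surface $(Y,m)$ over $L$ has a member $D$, defined over $L$, with the following property. Over any extension of $L$, a smooth member $C$ has $m(v)|_C$ trivial if and only if $C=D$.*

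*Proof.* Let $\ell_1,\ell_2$ be the strict transforms of the lines $p_3p_4$ and $p_1p_2$. Then
$$m(v)=[\ell_1]-[\ell_2],\qquad \ell_1\cdot\ell_2=1,\qquad -K_Y\cdot\ell_i=1 .$$
So $\ell_1$ and $\ell_2$ meet in a single point $q\in Y(L)$.

We have $o\notin\ell_1$. Otherwise the member through a second point of $\ell_1$ would contain $\ell_1$, contradicting (D3). Hence $q\ne o$, and there is a unique member $D$ through $q$.

A smooth member $C$ meets $\ell_i$ in one point $q_i$, and $m(v)|_C=\mathcal O((q_1)-(q_2))$. Since $C$ has genus 1, this is trivial exactly when $q_1=q_2$. That happens exactly when $q\in C$. ∎

## 4. Eisenstein-linear periods

In this section and the next we assume that $\rho\in k$. The following proposition shows that an $R$-linear period on a single fibre forces the surface to be one of those studied in [E].

**Proposition 4.1.** *Let $(Y,m,\iota)$ be a marked pair on $E_c$ over a field $F\supset k$, and suppose that its period $\psi$ is $R$-linear. Choose any equation (1) for $Y$.*

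(a) *We have $A=0$.*

(b) *Let $t$ be transcendental over $F$, and write $S(t)=S(1,t)$. Let $\iota_t:E_{S(t)}\to Y_{F(t)}$ be the inclusion of the member $t_1=t\,t_0$. Then the period*
$$\psi_t:\Lambda\to E_{S(t)}(F(t))$$
*of $(Y_{F(t)},m,\iota_t)$ is $R$-linear and injective.*

*Proof.* **An automorphism of order 3.** The marked pair $(Y,\,m\circ w,\,\iota\circ[\omega])$ has period
$$a\mapsto[\omega]^*\psi(wa)=[\omega]^{-1}\psi(wa)=\psi(a).$$
By Lemma 3.2 there is an automorphism $g$ of $Y$ with
$$g_*m=m\circ w,\qquad g\circ\iota=\iota\circ[\omega].\tag{2}$$
By Lemma 3.1, $g^3=1$.

**It preserves every member.** Work over $\bar F$. The order of $g$ is prime to the characteristic. So the fixed locus $Y^g$ is smooth, and its Euler characteristic equals the alternating trace of $g$ on $\ell$-adic cohomology [DL, Theorem 3.2].

The odd cohomology of $Y$ vanishes, and $H^2$ is spanned by $\operatorname{Pic}Y$. Both $w$ and $w^{-1}$ have trace $-4$ on $\Lambda$. Therefore
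$$\chi(Y^g)=1+(1-4)+1=-1 .$$
The fixed locus is a disjoint union of points and smooth projective curves, so it contains a curve $B$ of genus at least 2. By (D3), $B$ is not contained in a member. Thus $B$ dominates the base $\mathbb P^1$ of the pencil, and $g$ acts trivially on that base.

**Proof of (a).** The generic member is smooth, because the member $\iota(E_c)$ is. So $g$ induces an automorphism of order 3, fixing the origin, of the elliptic curve
$$y^2=x^3+A(1,t)x+S(1,t).$$
This forces $A=0$ and $g(t_0:t_1:x:y)=(t_0:t_1:\zeta x:y)$ with $\zeta\in\{\rho,\rho^2\}$.

The member $\iota(E_c)$ is now a curve $E_{c'}$, and $\iota:E_c\to E_{c'}$ is a scaling. So (2) gives $\zeta=\rho$.

**Proof of (b).** We have shown that $g\circ\iota_t=\iota_t\circ[\omega]$. Hence
$$\psi_t(wa)=\iota_t^*g_*m(a)=[\omega]_*\,\iota_t^*m(a)=[\omega]\psi_t(a),$$
so $\psi_t$ is $R$-linear.

The curve $E_{S(t)}$ is the generic fibre of the elliptic fibration $\tilde Y=\operatorname{Bl}_oY\to\mathbb P^1_F$. Suppose that $\psi_t(a)=0$. Then the pull-back of $m(a)$ to $\tilde Y$ is the class of a vertical divisor. All fibres are geometrically integral, so this class is $n$ times the class of a fibre, for some integer $n$. Intersecting with the exceptional curve over $o$ gives $n=0$. Hence $a=0$. ∎

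## 5. Proof of Theorem 1

Let $F\supset k$ be a field, and let
$$\psi:\Lambda\to E_c(F)\quad\text{be $R$-linear with kernel } Rv.\tag{3}$$
Since $Rv$ contains no root, Lemma 3.2 gives a marked pair $(Y,m,\iota)$ over $F$ with period $\psi$. By Proposition 4.1,
$$F(Y)=F(t)(x,y),\qquad y^2=x^3+S(t).$$
Define three configurations:
$$\begin{aligned}
\mathbf Q&=\bigl(E_c;\ \psi(b_1),\psi(b_2),\psi(b_3)\bigr) &&\text{over }F,\\
\mathbf P&=\bigl(E_{S(t)};\ \psi_t(b_1),\dots,\psi_t(b_4)\bigr) &&\text{over }F(t),\\
\mathbf P^+&=\bigl(E_{S(t)};\ \psi_t(b_1),\dots,\psi_t(b_4),\ (x,y)\bigr) &&\text{over }F(Y).
\end{aligned}$$
All these points have infinite order. This follows from (3), the injectivity of $\psi_t$, and the transcendence of $x$ over $F(t)$.

The next proposition says that the four points on the generic fibre determine both $\mathbf Q$ and $t$ rationally.

**Proposition 5.1.** *As subfields of $F(Y)$,*
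$$k(\mathbf Q)\subset k(\mathbf P)\subset k(\mathbf P^+),\qquad F\cdot k(\mathbf P)=F(t),\qquad F\cdot k(\mathbf P^+)=F(Y).$$

*Proof.* Put $L=F(t)$ and $L_0=k(\mathbf P)\subset L$.

**Step 1: rebuild the surface over $L_0$.** Let $\nu:E_{S(t)}\to E_{c_0}$ be the scaling that normalizes $\mathbf P$, and let $\lambda\in L^*$ be its parameter. Then $c_0\in L_0$.

The map $\psi_0=\nu\psi_t$ is $R$-linear and injective. It sends the basis $b_1,\dots,b_4$ into $E_{c_0}(L_0)$. Since $\rho\in L_0$, it sends all of $\Lambda$ into $E_{c_0}(L_0)$. By Lemma 3.2 there is a marked pair $(Y_0,m_0,\iota_0)$ **over $L_0$** with period $\psi_0$.

Over $L$, the marked pair $(Y_L,m,\iota_t\nu^{-1})$ has the same period. By Lemma 3.2 again, there is an isomorphism
$$\Phi:(Y_0)_L\to Y_L,\qquad \Phi_*m_0=m,\qquad \Phi\iota_0=\iota_t\nu^{-1}.$$

**Step 2: recover $\mathbf Q$.** Let $D_0\subset Y_0$ be the member given by Lemma 3.3. It is defined over $L_0$.

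Since $\psi(v)=0$, the curve $\Phi^{-1}(\iota(E_c))$ is a smooth member of $(Y_0)_L$ on which $m_0(v)$ is trivial. It therefore equals $(D_0)_L$. So $D_0$, with the base point as origin, is an elliptic curve over $L_0$ with $j$-invariant 0. Write it as $E_{c_1}$ with $c_1\in L_0^*$.

The classes $m_0(b_i)|_{D_0}$, for $i=1,2,3$, are $L_0$-points of this curve. They form a configuration over $L_0$, which $\iota^{-1}\Phi$ identifies with $\mathbf Q$ over $L$. The two configurations have the same normalization, so $k(\mathbf Q)\subset L_0$.

**Step 3: recover $t$.** Put $L_1=F\cdot L_0\subset L$. Both $(Y,m)$ and $(Y_0,m_0)$ are defined over $L_1$, so $\Phi$ is defined over $L_1$ by Lemma 3.1. Hence the member $\Phi\iota_0(E_{c_0})$ is defined over $L_1$. This member is $t_1=t\,t_0$. Thus $t\in L_1$, and $L_1=L$.

**Step 4: the fifth point.** The configurations $\mathbf P$ and $\mathbf P^+$ have the same first point, so they are normalized by the same $\lambda\in L^*$. Hence
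$$k(\mathbf P^+)=L_0(\lambda^2x,\lambda^3y).$$
This field contains $L_0$. By Step 3, its compositum with $F$ is $L(x,y)=F(Y)$. ∎

*Proof of Theorem 1.* Take $F=k(X_3)$, with generic configuration $(E_c;Q_1,Q_2,Q_3)$. Define an $R$-linear map $\psi$ by
$$\psi(b_i)=Q_i\quad(i=1,2,3),\qquad\psi(v)=0 .$$
The $Q_i$ are $R$-independent, so (3) holds. Here $k(\mathbf Q)=F$, and Proposition 5.1 gives
$$k(\mathbf P)=F(t),\qquad k(\mathbf P^+)=F(Y).$$
These fields have transcendence degrees 4 and 5 over $k$. By Lemma 2.1(b),
$$k(X_4)\cong F(t),\qquad k(X_5)\cong F(Y).$$
The marked surface $Y$ is rational over $F$. So $X_4$ is birational to $X_3\times\mathbb P^1$, and $X_5$ is birational to $X_3\times\mathbb P^2$. Both are rational by Lemma 2.2. ∎

**Remark.** The proof of Lemma 2.1(a) now gives $k(E^4)\cong F\bigl(t,\sqrt[6]{S(t)}\,\bigr)$. The intermediate fields $F\bigl(t,\sqrt{S(t)}\,\bigr)$ and $F\bigl(t,\sqrt[3]{S(t)}\,\bigr)$ are the function fields of $E^4/\mu_3$ and $E^4/\{\pm1\}$. So these two quotients are birationally fibred over $X_3$ by the curves of genus 2 and genus 4 whose level structures are compared in [E].

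## 6. Proof of Theorem 2

The variety $X_5$ dominates $X_n$ for $n\le5$, so it suffices to treat $X_5$. By Theorem 1 we may assume that $\rho\notin k$. Put
$$k'=k(\rho),\qquad F=k(X_3),\qquad F'=F(\rho).$$
By Lemma 2.2, $F$ is purely transcendental over $k$. Let $\gamma$ generate $\operatorname{Gal}(F'/F)$, and let $(E_c;Q_1,Q_2,Q_3)$ be the generic configuration over $F$. Then $\gamma([r]Q_i)=[\bar r]Q_i$ for all $r\in R$.

**A Galois-equivariant period.** The fixed lattice $\Lambda^\sigma$ has rank 4 and contains $v$. Choose $\mathbb Z$-independent vectors $a_1,a_2,a_3,a_4\in\Lambda^\sigma$ with $a_4=v$. They are $R$-independent, because $\sqrt{-3}$ maps the $(+1)$-eigenspace of $\sigma$ injectively into the $(-1)$-eigenspace.

Choose an integer $N>0$ with $N\Lambda\subset\bigoplus Ra_i$. Define $\psi:\Lambda\to E_c(F')$ by
$$\psi(a)=[r_1]Q_1+[r_2]Q_2+[r_3]Q_3,\qquad\text{where } Na=\sum_{i=1}^4 r_ia_i .$$
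This map is $R$-linear. Its kernel is $\Lambda\cap\mathbb Q(\omega)v=Rv$. It satisfies $\psi\circ\sigma=\gamma\circ\psi$.

**The surface descends to $F$.** Apply the construction in Lemma 3.2 over $F'$, obtaining $(Y,m,\iota)$. The extension $\tilde\psi$ also satisfies $\tilde\psi\circ\sigma=\gamma\circ\tilde\psi$.

Since $\sigma h=h$, the class $\tilde\psi(h)$ is fixed by $\gamma$. As $\operatorname{Pic}\bigl((E_c)_{F'}\bigr)=\mathbb Z\oplus E_c(F')$, it comes from a line bundle over $F$. So the embedding $E_c\to\mathbb P^2$ can be taken over $F$.

Since $\sigma$ exchanges $e_{2j-1}$ and $e_{2j}$, the points $p_{2j-1}$ and $p_{2j}$ are conjugate over $F$. Hence $Y=Z_{F'}$, where $Z$ is the blow-up of $\mathbb P^2_F$ at four closed points of degree 2. In particular, $F(Z)$ is purely transcendental over $k$.

**Five points over $F(Z)$.** Choose the equation (1) for $Z$ over $F$. By Proposition 4.1 it has $A=0$. Each $a_i$ is an integral combination of $h$ and the sums $e_{2j-1}+e_{2j}$, so $m(a_i)$ comes from a line bundle on $Z$. Thus $\psi_t(a_i)\in E_{S(t)}(F(t))$, and
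$$\mathbf T=\bigl(E_{S(t)};\ \psi_t(a_1),\dots,\psi_t(a_4),\ (x,y)\bigr)$$
is a configuration over $F(Z)$.

**These points are generic.** Apply §5 with $k'$ and $F'$ in place of $k$ and $F$. The points $\psi(b_1),\psi(b_2),\psi(b_3)$ of $\mathbf Q$ are $R$-independent $R$-linear combinations of $Q_1,Q_2,Q_3$. By Lemma 2.1(c), the field $k'(\mathbf Q)$ has transcendence degree 3. So $F'$ is algebraic over it.

By Proposition 5.1, $F'(Y)$ is then algebraic over $k'(\mathbf P^+)$. Hence $k'(\mathbf P^+)$ has transcendence degree 5.

The points of $\mathbf T$ are obtained from those of $\mathbf P^+$ by a matrix over $R$ of nonzero determinant. By Lemma 2.1(c), the field $k'(\mathbf T)=k'\cdot k(\mathbf T)$ has transcendence degree 5, and hence so does $k(\mathbf T)$. Lemma 2.1(b) now gives
$$k(X_5)\cong k(\mathbf T)\subset F(Z).$$
Since $F(Z)$ is purely transcendental over $k$, the variety $X_5$ is unirational over $k$. ∎

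We do not decide whether $X_4$ and $X_5$ are rational, rather than only unirational, over fields such as $\mathbb Q$ that do not contain $\rho$.
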